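\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Cplx}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathfrak B}
\newcommand{\Ent}{\operatorname{Ent}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\begin{abstract}
We prove that the Fourier transform on every finite group $G$, in every choice of bases, requires $\Omega(|G|\sqrt{\log|G|})$ arithmetic operations, with no restriction on depth or constants. The same bound holds for the rook monoid and its wreath products. We then construct transforms with $O(|G|\sqrt{\log|G|\log\log|G|})$ operations for all solvable groups, and for all groups with bounded nonabelian composition factors. The optimal exponent of the logarithm for these groups is therefore $1/2$. For solvable groups of bounded derived length, the bounds agree up to a constant factor.
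\end{abstract}

\title[The Complexity of Fourier Transforms]{The Complexity of Fourier Transforms on Finite Groups and Inverse Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a finite group, and choose one matrix representation $\rho$ from each class of irreducible complex representations of $G$. The {\em Fourier transform} takes a function $f:G\to\C$ to the list of matrices
\[
\hat f(\rho)=\sum_{g\in G}f(g)\rho(g).
\]
Write $\Cplx(G)$ for the least number of operations that computes this map, minimized over the choice of the $\rho$. For a cyclic group there is nothing to choose, and the map is the classical discrete Fourier transform. For a nonabelian group, each $\rho$ may be conjugated by any invertible matrix. Fast algorithms depend on using this freedom well, and a lower bound must allow for every possible use of it.

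The basic problem of the subject is to determine $\Cplx(G)$. Among the known upper bounds are:
\begin{itemize}
\item $O(|G|\log|G|)$ for supersolvable groups \cite{Baum},
\item $O(|G|\log^2|G|)$ for symmetric groups \cite{Maslen},
\item $O(|G|^{\omega/2+\epsilon})$ for all groups, where $\omega$ is the exponent of matrix multiplication \cite{Umans}, and
\item quasi-linear bounds for solvable groups and for $SL_2(\mathbb F_q)$ \cite{Solv}.
\end{itemize}
Malandro \cite{Malandro} carried the theory over to finite inverse semigroups $S$, and obtained $O(|S|\log^c|S|)$ algorithms for the rook monoid $R_n$ and its wreath products. In the other direction, Baum and Clausen \cite{BC} proved an $\Omega(|G|\log|G|)$ lower bound for all groups, but only for algorithms whose constants are bounded.

Without that restriction, the abelian case was settled in 2026. OpenAI \cite{OAFourier} proved the lower bound $\Omega(|G|\sqrt{\log|G|})$, and Alman \cite{Alman} proved the matching upper bound. See \cite{Tomar,Ye} for extensions to Kronecker powers and to circuits of given depth. These results concern fixed matrices with commutative or product structure. To our knowledge, no superlinear lower bound was known for general finite groups, and no $o(|G|\log|G|)$ upper bound was known for general $p$-groups. We prove the following.

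\begin{thma}[Corollary \ref{CorGroups}]
There is an absolute constant $c>0$ such that $\Cplx(G)\ge c|G|\sqrt{\log|G|}$ for every finite group $G$.
\end{thma}

\begin{thma}[Theorems \ref{ThmSolvable} and \ref{ThmBounded}]
If $G$ is solvable, or more generally if its nonabelian composition factors have bounded order, then
\[
\Cplx(G)=O\bigl(|G|\sqrt{\log|G|\log\log|G|}\bigr).
\]
If $G$ is solvable of bounded derived length, then $\Cplx(G)=\Theta(|G|\sqrt{\log|G|})$.
\end{thma}

\begin{thma}[Corollary \ref{CorRook}]
If $S=R_n$, or $S=G\wr R_n$ for a finite group $G$, then $\Cplx(S)=\Omega(|S|\sqrt{\log|S|})$.
\end{thma}

We also show that every Fourier transform on every finite group needs $|G|^{1+\Omega(1/d^2)}$ wires in depth $d$.

Three results from recent preprints are quoted without proof. The lower bounds rest on OpenAI's existence theorem for spectral flats (Theorem \ref{ThmFlat}), which also underlies the abelian lower bound. The upper bounds rest on theorems of Alman and Ye (Theorems \ref{ThmAlman} and \ref{ThmYe}).

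The paper is arranged as follows. Section \ref{SecFourier} fixes the computational model, and Section \ref{SecTensors} collects facts about tensors placed in the plane. In Section \ref{SecLower} we attach to a Fourier transform a tensor that does not depend on the choice of bases, and we use it to prove the lower bounds. Section \ref{SecUpper} constructs the algorithms. Section \ref{SecFuture} lists the questions that remain.

\section{Fourier Transforms and Their Complexity}
\label{SecFourier}

Logarithms are to base $2$. The entropy of a probability vector $p$ is $\Ent(p)=-\sum_k p_k\log p_k$.

\begin{defn}
A {\em linear circuit} is a sequence of gates, each of which computes $\alpha u+\beta v$, where $\alpha,\beta\in\C$ and $u,v$ are inputs or earlier gates. For a matrix $M$, let $L(M)$ be the least number of gates in a circuit in which every coordinate of $Mx$ occurs as a gate or an input.
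\end{defn}

Up to a constant factor, $L(M)$ is also the complexity of $x\mapsto Mx$ when all four arithmetic operations are allowed \cite[Chapter 13]{BCS}.

\begin{defn}
Let $\A$ be a semisimple algebra with a given basis. A {\em Fourier matrix} of $\A$ is the matrix of an algebra isomorphism $\A\to\bigoplus_\rho M_{d_\rho}(\C)$, with respect to that basis and the matrix units. Its rows are indexed by the triples $(\rho,i,k)$ with $1\le i,k\le d_\rho$. For a finite group or inverse semigroup $S$, let $\Cplx(S)$ be the minimum of $L(F)$ over the Fourier matrices $F$ of $\C S$ with basis $S$.
\end{defn}

The next class of matrices lets us treat groups and inverse semigroups together.

\begin{defn}
A {\em Fourier block of type $(r,G)$} is a Fourier matrix of $M_r(\C G)$ with basis $\{gE_{\alpha\beta}\}$. A {\em triangular Fourier matrix} is a block upper triangular matrix $M$ whose diagonal blocks are Fourier blocks. If $M$ has order $N$ and the blocks have types $(r_k,G_k)$, we put
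\[
p_k=\frac{r_k^2|G_k|}{N},\qquad h(M)=\sum_kp_k\log|G_k|.
\]
\end{defn}

\begin{lem}\label{LemTriangular}
Let $S$ be a finite inverse semigroup whose $\D$-class $D_k$ has $r_k$ idempotents and maximal subgroup $G_k$. After reordering its rows and columns, every Fourier matrix of $S$ is a triangular Fourier matrix with blocks of types $(r_k,G_k)$.
\end{lem}

\begin{proof}
By Steinberg's theorem \cite{Steinberg} (see also \cite[Section 4]{Malandro}), there are bijections $\phi$ from each $D_k$ onto the basis $\{gE_{\alpha\beta}\}$ of $M_{r_k}(\C G_k)$ such that $s\mapsto\sum_{t\le s}\phi(t)$ defines an isomorphism $\C S\to\bigoplus_kM_{r_k}(\C G_k)$. Embed $S$ in a rook monoid, and list the $\D$-classes by increasing rank. If $t<s$, then $t$ has smaller rank than $s$, so it lies in an earlier class.
\end{proof}

Our algorithms call two known ones.

\begin{thm}[Alman \cite{Alman}; see also {\cite[Theorem 14.2]{Ye}}]\label{ThmAlman}
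If $F$ is the character table of an abelian group of order $N$, then $L(F)=O(N\sqrt{\log N})$, with an absolute constant.
\end{thm}

\begin{thm}[Ye]\label{ThmYe}
If a matrix $M$ of order $N\ge2$ is a Kronecker product of square matrices of order at most $b$, then $L(M)=O_b(N\sqrt{\log N})$.
\end{thm}

The second statement is \cite[Theorem 14.3]{Ye} at depth $\lceil\sqrt{\log N}\rceil$.

\section{Placed Tensors}
\label{SecTensors}

Let $X$ be a finite set of at least two points in the Euclidean plane. A {\em placed tensor} is an element of $\bigotimes_{x\in X}V_x$, where the $V_x$ are finite-dimensional complex vector spaces. We write $[i]_x$ for a basis vector of $V_x$, and we omit factors with $V_x=\C$. We write $T'\le T$ if $T'$ is obtained from $T$ by applying a linear map at each point. The product $T\boxtimes T'$ has the space $V_x\otimes V'_x$ at $x$.

For $Y\subseteq X$, let $w(Y)$ be half the perimeter of the convex hull of $Y$. In particular, $w(x,y)$ is the distance $|xy|$. A {\em shared label} of size $q$ on $Y$ is the tensor
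\[
\Delta_q(Y)=\sum_{i=1}^q\bigotimes_{y\in Y}[i]_y.
\]

We use the existence theorem for spectral flats \cite[Theorem 1.2]{OAFlat} in the following planar form; compare \cite[Theorem 2]{NC} and \cite[Section 17]{Ye}.

\begin{thm}[OpenAI]\label{ThmFlat}
There is a real-valued function $H$ on nonzero placed tensors, extended by $H(0)=-\infty$, such that
\begin{enumerate}
\item $H(T\boxtimes T')=H(T)+H(T')$,
\item $H(T')\le H(T)$ whenever $T'\le T$,
\item $H(\Delta_q(Y))=w(Y)\log q$, and
\item $H(T_1+\cdots+T_m)\le\max_iH(T_i)+w(X)\log m$.
\end{enumerate}
\end{thm}

We call $H(T)$ the {\em price} of $T$. The first two consequences below are standard arguments about asymptotic spectra.

\begin{lem}\label{LemDegen}
If $T_0+zT_1+\cdots+z^kT_k\le T$ for all $z\ne0$, then $H(T_0)\le H(T)$.
\end{lem}

\begin{proof}
By interpolation, $T_0^{\boxtimes n}$ is a sum of $kn+1$ tensors that are $\le T^{\boxtimes n}$. Thus $nH(T_0)\le nH(T)+w(X)\log(kn+1)$. Let $n\to\infty$.
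\end{proof}

\begin{lem}\label{LemSum}
Let $T_1,\dots,T_m$ be nonzero tensors placed on $Y\subseteq X$, and let $T$ be their direct sum, taken at every point of $Y$. Then
\[
H(T)=\max_p\Bigl(w(Y)\Ent(p)+\sum_kp_kH(T_k)\Bigr),
\]
where $p$ ranges over probability vectors.
\end{lem}

\begin{proof}
The tensor $T^{\boxtimes n}$ is the direct sum, over $n_1+\cdots+n_m=n$, of the tensors
\[
\Delta_{\binom{n}{n_1,\dots,n_m}}(Y)\boxtimes T_1^{\boxtimes n_1}\boxtimes\cdots\boxtimes T_m^{\boxtimes n_m}.
\]
There are at most $(n+1)^m$ summands. By (2) and (4), $nH(T)$ is within $O(\log n)$ of the largest of their prices. Divide by $n$ and apply Stirling's formula.
\end{proof}

The third consequence bounds the cost of copying a label from two points to a third. Its proof adapts the separation argument of \cite{OANine}.

\begin{lem}\label{LemCopy}
Let $x,y,v\in X$ be distinct. Suppose that $T=\sum_{i=1}^q[i]_x[i]_y\boxtimes T_i$, and put $T^+=\sum_{i=1}^q[i]_x[i]_y[i]_v\boxtimes T_i$. Then
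\[
H(T^+)\le H(T)+\bigl(w(x,y,v)-|xy|\bigr)\log q.
\]
\end{lem}

\begin{proof}
A discrete Fourier transform at each point turns $\Delta_{3q}(x,y,v)$ into a nonzero multiple of $\sum[\alpha]_x[\beta]_y[\gamma]_v$, summed over $\alpha+\beta+\gamma\equiv0\pmod{3q}$. Multiply this tensor by $T$. With $j,k,l$ ranging over $\{1,\dots,q\}$, and for $z\neq 0$, apply the maps
\begin{align*}
[i,\alpha]_x&\mapsto\sum_{k:\,k-2i\equiv\alpha}z^{ik-i^2}[i,k]_x,\\
[i,\beta]_y&\mapsto\sum_{l:\,-l\equiv\beta}z^{-il}[i,l]_y,\qquad
[\gamma]_v\mapsto\sum_{j:\,2j\equiv\gamma}z^{j^2}[j]_v.
\end{align*}
The surviving terms have $k-l+2(j-i)\equiv0$. This integer has absolute value less than $3q$, so it is zero. The exponent of $z$ is then $i(k-l)-i^2+j^2=(i-j)^2$. The constant term in $z$ has $j=i$ and $k=l$, and so equals $T^+\boxtimes\Delta_q(x,y)$. By Lemma \ref{LemDegen},
\[
H(T^+)+|xy|\log q\le H(T)+w(x,y,v)\log(3q).
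\]
To remove the factor $3$, apply this inequality to $T^{\boxtimes n}$ and let $n\to\infty$.
\end{proof}

\section{Lower Bounds---A General Approach}
\label{SecLower}

The abelian argument of \cite{OAFourier} copies the row index of a matrix to two corners of a thin rectangle, copies the column index to the other two, and computes the price. For a nonabelian group, the resulting tensor depends on the bases of the representations. We instead put the two indices of $\rho(g)_{ik}$ at different points, where a change of basis costs nothing. Adding one summation index between those points produces the multiplication table of the group.

\subsection{The Tensor of a Matrix}

For small $\lambda>0$, consider the points
\[
o=(0,0),\quad a=(-5,2\lambda),\quad b=(-1,0),\quad b'=(-1,\lambda),\quad c=(5,2\lambda).
\]
Write $\bar x=-x$. Let $X$ consist of these points and their negatives, so that $w(X)=10+4\lambda$. Let $Y=\{b,b',c,\bar b\}$.

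\begin{defn}
Let $M$ be a matrix of order $N=\sum_\rho d_\rho^2$ whose rows are indexed by the triples $(\rho,i,k)$ with $1\le i,k\le d_\rho$. Put
\[
T(M)=\sum_{g,\rho}\ \sum_{i,j,k=1}^{d_\rho}M_{(\rho,i,k),g}\,[g]_b\,[g]_{b'}\,[\rho,i,j]_c\,[\rho,j,k]_{\bar b},
\]
where $g$ ranges over the columns. Let $\overline T(M)$ be the same tensor with each point $x$ replaced by $\bar x$.
\end{defn}

The estimates below involve four lengths. Each has the form $6+\lambda/2+\theta\lambda^2+O(\lambda^4)$, with $\theta$ as shown:
\begin{align*}
\delta&=w(Y),&\theta&=70/240,\\
\sigma&=\tfrac12\bigl(w(b,b',c)+w(b,b',\bar b)+|c\bar b|\bigr),&\theta&=100/240,\\
\mu&=|a\bar a|-w(a,b,b')+|bb'|,&\theta&=117/240,\\
\kappa&=w(b,b',o)+|o\bar b|+|c\bar b|,&\theta&=180/240.
\end{align*}
To check these values, use $|bb'|=\lambda$, $|b\bar b|=2$, $|bo|=|o\bar b|=1$, and the following expansions, valid up to $O(\lambda^4)$:
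\begin{align*}
|a\bar a|&=10+\tfrac45\lambda^2,&|ab|=|c\bar b|&=4+\tfrac12\lambda^2,&|ab'|&=4+\tfrac18\lambda^2,\\
|bc|&=6+\tfrac13\lambda^2,&|b'c|&=6+\tfrac1{12}\lambda^2,&|b'\bar b|&=2+\tfrac14\lambda^2,\\
|b'o|&=1+\tfrac12\lambda^2.
\end{align*}
Put $\nu=\delta+\frac34(\mu-\delta)$, for which $\theta=421/960$. We may therefore fix an absolute constant $\lambda_0\in(0,1/50]$ such that, for $0<\lambda\le\lambda_0$,
\begin{equation}\label{Gaps}
\delta\le\sigma\le\mu,\qquad\nu-\sigma\ge\frac{\lambda^2}{50},\qquad\kappa-\nu\le\frac{\lambda^2}{3},\qquad w(X)\le11.
\end{equation}
We assume from now on that $\lambda$ lies in this range.

\subsection{Sparse Matrices and Matrices of Low Rank}

\begin{lem}\label{LemUpper}
Let $t\ge1$ and $r>0$ be real numbers.
\begin{enumerate}
\item If each row of $M$ has at most $t$ nonzero entries, then $H(T(M))\le\sigma\log N+\lambda\log t$.
\item If $M$ has rank at most $r$, then $H(T(M))\le\kappa\log N+\log(r/N)$.
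\end{enumerate}
The same bounds hold for $\overline T(M)$.
\end{lem}

\begin{proof}
We may assume that $M\ne0$ and that $t$ and $r$ are integers.

(1) The tensor $T(I)$ of the identity matrix is the direct sum on $Y$ of the tensors
\begin{equation}\label{Wd}
W_d=\Delta_d(b,b',c)\boxtimes\Delta_d(b,b',\bar b)\boxtimes\Delta_d(c,\bar b)
\end{equation}
for $d=d_\rho$. The three factors carry $i$, $k$ and $j$, respectively, and $H(W_d)=\sigma\log d^2$. By Lemma \ref{LemSum} and $\delta\le\sigma$,
\[
H(T(I))\le\sigma\max_p\Bigl(\Ent(p)+\sum_\rho p_\rho\log d_\rho^2\Bigr)=\sigma\log N.
\]
In $T(I)$, both $b$ and $b'$ hold the whole row index $u=(\rho,i,k)$. Let $g(u,1),g(u,2),\dots$ be the columns in which row $u$ of $M$ is nonzero. In $T(I)\boxtimes\Delta_t(b,b')$, send $[u,m]_b$ to $M_{u,g(u,m)}[g(u,m)]_b$ and $[u,m]_{b'}$ to $[g(u,m)]_{b'}$, with unused pairs sent to zero. The result is $T(M)$.

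(2) Write $M=PQ$ with inner dimension $r$, and start from
\[
\Delta_N(b,b',o)\boxtimes\Delta_r(o,\bar b)\boxtimes\Delta_N(\bar b,c),
\]
with labels $g$, $m$ and $(\rho,i,j)$. At $o$, send $[g,m]$ to the scalar $Q_{m,g}$. At $\bar b$, send $[m,\rho,i,j]$ to $\sum_kP_{(\rho,i,k),m}[\rho,j,k]$. The result is $T(M)$, and the price of the starting tensor is $(\kappa-1)\log N+\log r$.

Only lengths enter these arguments, so they also apply to $\overline T(M)$.
\end{proof}

\subsection{The Price of a Fourier Matrix}

Put $\Phi(M)=\frac12\bigl(H(T(M))+H(\overline T(M))\bigr)$. The next theorem is the central step.

\begin{thm}\label{ThmPrice}
If $F$ is any Fourier matrix of a finite group $G$, then $\Phi(F)\ge\mu\log|G|$.
\end{thm}

\begin{proof}
Schur's orthogonality relations give
\[
\sum_{xy=g}\rho(x)_{ij}\,\rho'(y)_{j'k}=
\begin{cases}\dfrac{|G|}{d_\rho}\rho(g)_{ik}&\text{if }\rho=\rho'\text{ and }j=j',\\[1ex]0&\text{otherwise.}\end{cases}
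\]
Hence, after rescaling at $c$ and applying $F^{-1}$ at $c$ and at $\bar b$, the tensor $T(F)$ becomes
\[
\sum_{xy=g}[g]_b[g]_{b'}[x]_c[y]_{\bar b}.
\]
Copy $g$ from $b,b'$ to $a$ by Lemma \ref{LemCopy}, and then send every $[g]_{b'}$ to $1$. Treat $\overline T(F)$ in the same way. We obtain
\[
\Lambda=\sum_{xy=g}[g]_a[g]_b[x]_c[y]_{\bar b},\qquad
\overline\Lambda=\sum_{x'y'=g'}[g']_{\bar a}[g']_{\bar b}[x']_{\bar c}[y']_b,
\]
with
\begin{equation}\label{Half}
H(\Lambda\boxtimes\overline\Lambda)\le2\Phi(F)+2\bigl(w(a,b,b')-|bb'|\bigr)\log|G|.
\end{equation}

In $\Lambda\boxtimes\overline\Lambda$, contract the two factors at $b$, and contract the two factors at $\bar b$. These are linear maps at single points. They impose $y'=g$ and $g'=y$, and therefore $x'=yg^{-1}=x^{-1}$. After relabelling the basis at $\bar c$, we are left with
\[
\Gamma=\sum_{x,y\in G}[xy]_a[y]_{\bar a}[x]_c[x]_{\bar c}\ \le\ \Lambda\boxtimes\overline\Lambda.
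\]
Now copy $x$ from $c,\bar c$ to $a$, and apply the bijection $[xy,x]\mapsto[y,x]$ at $a$. This gives $\Delta_{|G|}(c,\bar c,a)\boxtimes\Delta_{|G|}(a,\bar a)$. Lemma \ref{LemCopy} therefore yields
\[
H(\Gamma)\ge\bigl(|c\bar c|+|a\bar a|\bigr)\log|G|=2|a\bar a|\log|G|.
\]
Comparison with (\ref{Half}) completes the proof.
\end{proof}

\begin{cor}\label{CorPrice}
If $M$ is a triangular Fourier matrix of order $N$, then
\[
\Phi(M)\ge\delta\log N+(\mu-\delta)h(M).
\]
\end{cor}

\begin{proof}
First let $F_k$ be a Fourier block of type $(r_k,G_k)$. Conjugating a representation acts on the index $i$ at $c$ and on the last index at $\bar b$, so it does not change the price. We may thus take the representations to be $gE_{\alpha\beta}\mapsto E_{\alpha\beta}\otimes\rho(g)$. Then $T(F_k)$ is the product of the tensor $W_{r_k}$ of (\ref{Wd}) and the tensor of a Fourier matrix of $G_k$. By Theorem \ref{ThmPrice},
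\[
\Phi(F_k)\ge\sigma\log r_k^2+\mu\log|G_k|\ge\delta\log(r_k^2|G_k|)+(\mu-\delta)\log|G_k|.
\]

Next, scale the labels of the $l$th column block of $M$ by $z^l$ at $b$, and the labels of the $k$th row block by $z^{-k}$ at $c$. Since $M$ is block upper triangular, the result is a polynomial in $z$. Its constant term is the direct sum of the $T(F_k)$. Apply Lemmas \ref{LemDegen} and \ref{LemSum} to $T(M)$ and to $\overline T(M)$, with $p_k=r_k^2|G_k|/N$ in both cases. This gives
\[
\Phi(M)\ge\delta\Ent(p)+\sum_kp_k\Phi(F_k).
\]
Finally, $\Ent(p)+\sum_kp_k\log(r_k^2|G_k|)=\log N$.
\end{proof}

It follows that Fourier matrices cannot be close to sparse matrices in rank.

\begin{thm}\label{ThmRigid}
Let $M$ be a triangular Fourier matrix of order $N$ with $h(M)\ge\frac34\log N$. Suppose that $M=M_1+M_2$, where each row of $M_1$ has at most $t\ge1$ nonzero entries and $M_2$ has rank at most $r>0$. Then, for every $\lambda\in(0,\lambda_0]$,
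\[
\log t\ge\frac{\lambda}{50}\log N-\frac{11}{\lambda}
\qquad\text{or}\qquad
\log\frac rN\ge-\frac{\lambda^2}{3}\log N-11.
\]
\end{thm}

\begin{proof}
Both $T$ and $\overline T$ are linear in the matrix. Corollary \ref{CorPrice}, Theorem \ref{ThmFlat}(4) and Lemma \ref{LemUpper} give
\[
\nu\log N\le\Phi(M)\le11+\max\{\sigma\log N+\lambda\log t,\ \kappa\log N+\log(r/N)\}.
\]
Now use (\ref{Gaps}).
\end{proof}

\subsection{Lower Bounds for Circuits}

Valiant \cite{Valiant} showed that a small circuit of logarithmic depth computes the sum of a sparse matrix and a matrix of low rank. For unrestricted depth, we obtain such a decomposition for a triangular array of copies of the matrix. The use of triangular arrays, and the comparison of a shift with a unipotent matrix, are suggested by Alman's algorithm \cite{Alman} as described in \cite[Section 15]{Ye}.

\begin{lem}\label{LemBatch}
Let $M$ have order $N$, put $s=L(M)+N$, and let $\ell\ge1$ be an integer. There is a block upper triangular matrix with $\ell$ diagonal blocks, all equal to $M$, which is the sum of a matrix with at most $\ell2^{\ell+1}$ nonzero entries per row and a matrix of rank at most $s$.
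\end{lem}

\begin{proof}
Take a circuit with $s$ gates in which every output is a gate. The vector $v$ of gate values satisfies $v=Kv+Bx$, where $K$ is strictly triangular and each row of $(K\ B)$ has at most two nonzero entries. Thus $M=C(I-K)^{-1}B$, where each row of $C$ selects one gate. For an $\ell\times\ell$ matrix $U$, put
\[
M(U)=(I\otimes C)(I-U\otimes K)^{-1}(I\otimes B)=\sum_{j\ge0}U^j\otimes CK^jB.
\]

The companion matrices of $(z-1)^\ell$ and $z^\ell$ differ in one column. Conjugating them simultaneously, we obtain an upper unitriangular $U$ and a matrix $Z$ such that $Z^\ell=0$ and $U-Z$ has rank one. Then $M(U)$ is block upper triangular with diagonal blocks $M$.

Each row of $CK^jB$ has at most $2^{j+1}$ nonzero entries, and only the terms with $j<\ell$ contribute to $M(Z)$. So each row of $M(Z)$ has at most $\ell2^{\ell+1}$ nonzero entries. Finally,
\[
(I-U\otimes K)^{-1}-(I-Z\otimes K)^{-1}=(I-U\otimes K)^{-1}\bigl((U-Z)\otimes K\bigr)(I-Z\otimes K)^{-1},
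\]
so $M(U)-M(Z)$ has rank at most $s$.
\end{proof}

\begin{thm}\label{ThmLower}
There are absolute constants $c_0>0$ and $N_0$ such that every triangular Fourier matrix $M$ of order $N\ge N_0$ with $h(M)\ge\frac45\log N$ satisfies
\[
L(M)\ge c_0N\sqrt{\log N}.
\]
\end{thm}

\begin{proof}
Apply Lemma \ref{LemBatch} with $\ell=\lceil\sqrt{\log N}\rceil$. It produces a triangular Fourier matrix $M'$ of order $N'=\ell N$ with $h(M')=h(M)$. Put $\lambda=150/\sqrt{\log N'}$. For large $N$ we have $h(M')\ge\frac34\log N'$ and $\lambda\le\lambda_0$, so Theorem \ref{ThmRigid} applies with $t=\ell2^{\ell+1}$ and $r=L(M)+N$.

The first alternative reads $\log t\ge(3-\frac{11}{150})\sqrt{\log N'}$, which is false for large $N$. The second therefore holds, and it says that $L(M)+N\ge2^{-7511}\ell N$. Since $\ell\to\infty$, the theorem follows.
\end{proof}

\begin{cor}\label{CorGroups}
There is an absolute constant $c>0$ such that $\Cplx(G)\ge c|G|\sqrt{\log|G|}$ for every finite group $G$.
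\end{cor}

\begin{proof}
A Fourier matrix $F$ of $G$ has $h(F)=\log|G|$. For $2\le|G|<N_0$, the trivial representation requires at least one gate, so it suffices to decrease the constant.
\end{proof}

\begin{cor}\label{CorRook}
For all sufficiently large $n$ and every finite group $G$, the monoid $S=G\wr R_n$ satisfies $\Cplx(S)\ge c_0|S|\sqrt{\log|S|}$.
\end{cor}

\begin{proof}
The $\D$-classes of $S$ have $r_k=\binom nk$ and $G_k=G\wr S_k$ for $0\le k\le n$ \cite[Section 6]{Malandro}. By Lemma \ref{LemTriangular}, any Fourier matrix $M$ of $S$ has
\[
h(M)=\log|S|-\Ent(p)-\sum_kp_k\log r_k^2\ge\log|S|-\log(n+1)-2n.
\]
Since $|S|\ge n!$, this is at least $\frac45\log|S|$ for large $n$.
\end{proof}

\noindent{\bf Remark:} Some hypothesis on the subgroups is necessary. A chain, viewed as a semilattice, has a Fourier transform of linear complexity.

Theorem \ref{ThmRigid} also applies to circuits of given depth. For abelian groups, the order $1/d^2$ below is known and is optimal when $d\le\sqrt{\log|G|}$ \cite[Theorem 14.2]{Ye}.

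\begin{thm}
There is an absolute constant $c_1>0$ with the following property. If a Fourier matrix of a group of order $N$ is a product of $d$ matrices, then these have at least $c_1N^{1+c_1/d^2}$ nonzero entries in total.
\end{thm}

\begin{proof}
Let $s\ge N$ be the total. Put $\lambda=\lambda_0/d$ and $q=2^{12}(s/N)N^{\lambda^2/3}$. In each factor, replace by zero every row with more than $q$ nonzero entries. The product changes by a matrix of rank at most $r=s/q$, and the new product has at most $t=q^d$ nonzero entries per row. The second alternative of Theorem \ref{ThmRigid} fails by the choice of $q$. The first gives
\[
\log\frac sN\ge\Bigl(\frac{\lambda_0}{50}-\frac{\lambda_0^2}{3}\Bigr)\frac{\log N}{d^2}-12-\frac{11}{\lambda_0},
\]
and the coefficient of $\log N$ is positive.
\end{proof}

\section{FFTs for Solvable Groups and Beyond}
\label{SecUpper}

An algorithm that makes one pass over the data for each composition factor spends about $|G|\log|G|$ operations on a $2$-group. To do better, we remove a whole normal subgroup at a time. Clifford theory describes what remains: the twisted algebra of a groupoid. As in \cite{Malandro,Steinberg}, this is a direct sum of matrix algebras over the algebras of its subgroups.

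\subsection{Twisted Group Algebras}

\begin{defn}
A {\em twisted group algebra} of $G$ is an associative algebra with a basis $\{u_g\}_{g\in G}$ such that $u_gu_h$ is always a nonzero multiple of $u_{gh}$. Such an algebra is semisimple. Let $\tau(G)$ be the least number such that every twisted group algebra of $G$, with any such basis, has a Fourier matrix $F$ with $L(F)\le\tau(G)|G|$.
\end{defn}

In particular, $\Cplx(G)\le\tau(G)|G|$. Fix a twisted group algebra $\A$ of $G$ and a normal subgroup $K$. Let $\B$ be the span of the $u_x$ with $x\in K$, and let $\{\pi_\chi\}$ be a complete set of irreducible matrix representations of $\B$, of dimensions $m_\chi$. Conjugation defines an action of $G/K$ on the labels $\chi$. For each $g\in G$ there are invertible matrices $W_{g,\chi}$ with
\begin{equation}\label{Intertwine}
\pi_{g\chi}(u_gfu_g^{-1})=W_{g,\chi}\,\pi_\chi(f)\,W_{g,\chi}^{-1}\qquad(f\in\B).
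\end{equation}

\begin{defn}
We say that $K$ has {\em cost} $\beta$ in $G$ if, for every $\A$, the $\pi_\chi$ and $W_{g,\chi}$ can be chosen so that the Fourier matrix of $\B$ has complexity at most $\beta|K|$, and $L(W_{g,\chi}^T)\le\beta m_\chi$ for all $g$ and $\chi$.
\end{defn}

\begin{thm}\label{ThmReduce}
If $K$ has cost $\beta$ in $G$, then
\[
\tau(G)\le2\beta+2+\max_{Q\le G/K}\tau(Q).
\]
\end{thm}

\begin{proof}
Choose a representative for each $t\in G/K$, and write $u_t$ and $W_{t,\chi}$ accordingly. Then $\A=\bigoplus_t\B u_t$, and $u_su_t=v_{s,t}u_{st}$ for a unit $v_{s,t}\in\B$. By (\ref{Intertwine}) and Schur's lemma, there are nonzero scalars $\gamma(s,t,\chi)$ with
\[
\pi_{st\chi}(v_{s,t})W_{st,\chi}=\gamma(s,t,\chi)W_{s,t\chi}W_{t,\chi}.
\]
Introduce symbols $y_{t,\chi}$ that commute with matrices and multiply by the rule $y_{s,t\chi}y_{t,\chi}=\gamma(s,t,\chi)y_{st,\chi}$, all other products being zero. Define
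\[
\Psi:\A\to\bigoplus_{t,\chi}M_{m_\chi}(\C)\,y_{t,\chi},\qquad
\Psi(fu_t)=\sum_\chi\pi_{t\chi}(f)W_{t,\chi}\,y_{t,\chi}.
\]
This map is bijective, since it is so for each $t$. It is multiplicative, because
\[
\Psi(fu_s)\Psi(f'u_t)=\sum_\chi\pi_{st\chi}(fu_sf'u_s^{-1}v_{s,t})W_{st,\chi}\,y_{st,\chi}=\Psi(fu_sf'u_t).
\]
To compute it, rescale the input to the form $\sum_tf_tu_t$, transform each $f_t$, and multiply each row of $\pi_{t\chi}(f_t)$ by $W_{t,\chi}$. This takes at most $(1+2\beta)|G|$ gates.

The target of $\Psi$ is a direct sum over the orbits $\mathcal O$ of $G/K$. Fix an orbit, a point $\chi_0\in\mathcal O$, and its stabilizer $Q$. The $y_{t,\chi_0}$ with $t\in Q$ span a twisted group algebra $\A_Q$ of $Q$. Let $e_\chi$ be the nonzero idempotent multiple of $y_{1,\chi}$. For each $\chi\in\mathcal O$, choose $t$ with $t\chi_0=\chi$, put $p_\chi=y_{t,\chi_0}$, and let $q_\chi$ be the multiple of $y_{t^{-1},\chi}$ with $q_\chi p_\chi=e_{\chi_0}$. Then $p_\chi q_\chi=e_\chi$, and
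\[
y_{t,\chi}\mapsto(q_{t\chi}\,y_{t,\chi}\,p_\chi)E_{t\chi,\chi}
\]
identifies the summand for $\mathcal O$ with $M_{m_{\chi_0}|\mathcal O|}(\A_Q)$.

This identification sends basis elements to multiples of basis elements, so it takes at most $|G|$ gates over all orbits. It remains to apply a Fourier transform of $\A_Q$ to each matrix entry. The dimensions of these entries add up to $|G|$.
\end{proof}

\subsection{Abelian Normal Subgroups}

The point of the next lemma is that each intertwiner is a single layer of abelian Fourier transforms. This is the familiar form of the operator between two models of a representation of a Heisenberg group.

\begin{lem}\label{LemAbelian}
A nontrivial abelian normal subgroup $K$ has cost $O(\sqrt{\log|K|})$.
\end{lem}

\begin{proof}
Write $K$ additively, and define an alternating bicharacter by $u_xu_y=\langle x,y\rangle u_yu_x$. Let $A$ be maximal among the subgroups on which it is trivial, so that $A^\perp=A$. The $u_x$ with $x\in A$ commute. After dividing them by the values of one character of their span, we may identify that span with $\C A$.

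Let $V$ be an irreducible $\B$-module, and let $v\in V$ be an eigenvector of $\C A$. The vectors $u_xv$, for $x$ in a transversal of $A$, are eigenvectors with distinct characters. They span $V$, so they form a basis. Use such bases to define the $\pi_\chi$.

Write $f\in\B$ as $\sum_{x\in K/A}u_xf_x$ with $f_x\in\C A$. If a basis vector $v$ has character $\psi$, then $fv=\sum_x\psi(f_x)u_xv$, and the $u_xv$ are multiples of distinct basis vectors. Every entry of $\pi_\chi(f)$ is thus a multiple of some $\psi(f_x)$. By Theorem \ref{ThmAlman}, the transform of $\B$ takes $O(|K|\sqrt{\log|K|})$ gates.

Now fix $g$ and $\chi$, let $V$ be the module of $\pi_\chi$, and put $A'=g^{-1}Ag$. Conjugation preserves the bicharacter, so $A'^\perp=A'$. By (\ref{Intertwine}), the rows of $W_{g,\chi}$ are joint eigenfunctionals of the $u_y$ with $y\in A'$. The joint eigenspaces of these operators are lines, so this determines the rows up to order and scaling.

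Put $J=A\cap A'$. Then $J^\perp=A+A'$, and the bicharacter pairs $A/J$ perfectly with $A'/J$. The matrix $W_{g,\chi}$ splits into blocks according to the joint eigenspaces $V_0$ of the $u_x$ with $x\in J$. In one such space, choose an $A$-eigenvector $v$ and an $A'$-eigenfunctional $\xi$, with eigenvalues $\psi(x)$ and $\psi'(y)$. Up to scaling, the $A$-eigenvectors in $V_0$ are the $u_yv$ with $y\in A'/J$, and the $A'$-eigenfunctionals are the $\xi u_x$ with $x\in A/J$. We have
\[
\xi(u_xu_yv)=\langle x,y\rangle\,\psi(x)\,\psi'(y)\,\xi(v).
\]
Each block is therefore the character table of $A/J$, up to permuting and scaling its rows and columns. The same is true of its transpose, and Theorem \ref{ThmAlman} applies again.
\end{proof}

\begin{cor}\label{CorSeries}
Let $1=K_0\le\cdots\le K_d$ be normal subgroups of $G$ with abelian quotients $K_i/K_{i-1}$. Then, for an absolute constant $C$,
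\[
\tau(G)\le C\sum_{i=1}^d\sqrt{\log|K_i/K_{i-1}|}+\max_{Q\le G/K_d}\tau(Q).
\]
\end{cor}

\begin{proof}
Use induction on $d$. We may assume that $K_1\ne1$, and we apply Theorem \ref{ThmReduce} and Lemma \ref{LemAbelian} to $K_1$. A subgroup $Q\le G/K_1$ has the normal subgroups $Q\cap(K_i/K_1)$. Their successive quotients embed in the $K_i/K_{i-1}$, and the quotient of $Q$ by the last one embeds in $G/K_d$.
\end{proof}

\begin{thm}\label{ThmSolvable}
If $G$ is solvable of derived length $d$ and $|G|\ge4$, then
\[
\Cplx(G)=O\bigl(|G|\sqrt{d\log|G|}\bigr)=O\bigl(|G|\sqrt{\log|G|\log\log|G|}\bigr).
\]
For bounded $d$, we have $\Cplx(G)=\Theta(|G|\sqrt{\log|G|})$.
\end{thm}

\begin{proof}
Apply Corollary \ref{CorSeries} to the derived series, and use the Cauchy--Schwarz inequality. A solvable group of composition length $n$ has derived length $O(\log(n+1))$ \cite{Glasby}, which gives the second bound. The lower bound is Corollary \ref{CorGroups}.
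\end{proof}

\noindent{\bf Remark:} The order $|G|\sqrt{\log|G|}$ is also exact for the upper unitriangular $n\times n$ matrices over $\mathbb F_q$, uniformly in $n\ge2$ and $q$. Filter the group by the vanishing of the first $2^j-1$ superdiagonals. The $j$th quotient is abelian of order at most $q^{2^jn}$, so the sum in Corollary \ref{CorSeries} is $O(n\sqrt{\log q})$.

\subsection{Bounded Composition Factors}

Fix $b\ge60$. Let $\mathcal G_b$ be the class of finite groups whose nonabelian composition factors have order at most $b$. It is closed under subgroups and quotients.

\begin{lem}\label{LemSimple}
If a nontrivial normal subgroup $K=P_1\times\cdots\times P_k$ is a product of nonabelian simple groups of order at most $b$, then it has cost $O_b(\sqrt{\log|K|})$.
\end{lem}

\begin{proof}
For $x\in P_i$ and $y\in P_j$ with $i\ne j$, the scalar $u_xu_yu_x^{-1}u_y^{-1}$ is multiplicative in $x$. It equals $1$ because $P_i$ is perfect. Up to rescaling the basis, $\B$ is therefore the tensor product of the twisted group algebras of the $P_i$. Take the $\pi_\chi$ to be tensor products of fixed representations of the factors, so that the Fourier matrix is a Kronecker product. Conjugation by $u_g$ permutes the factors. Hence $W_{g,\chi}$ may be taken to be a permutation matrix times a Kronecker product of matrices of order at most $b$. Apply Theorem \ref{ThmYe}.
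\end{proof}

\begin{thm}\label{ThmBounded}
If $G\in\mathcal G_b$ and $|G|\ge4$, then
\[
\Cplx(G)=O_b\bigl(|G|\sqrt{\log|G|\log\log|G|}\bigr).
\]
\end{thm}

\begin{proof}
Let $\tau_b(\ell)$ be the maximum of $\tau(G)$ over $G\in\mathcal G_b$ with $\log|G|\le\ell$. Put $\alpha=2\log(b!)$ and $\epsilon=1/(8\alpha)$. It suffices to show that, for $\ell\ge2$,
\begin{equation}\label{Recurrence}
\tau_b(\ell)\le O_b(\sqrt{\ell\log\ell})+\tau_b((1-\epsilon)\ell),
\end{equation}
since iteration then gives a geometric series.

Let $G\in\mathcal G_b$ have $\log|G|\le\ell$, and let $R$ be its largest solvable normal subgroup. Corollary \ref{CorSeries}, applied to the derived series of $R$, gives $\tau(G)\le O(\sqrt{\ell\log\ell})+\tau(Q)$ for some $Q\le G/R$. If $\log|Q|\le(1-\epsilon)\ell$, then (\ref{Recurrence}) holds for $G$. Assume otherwise, so that $Q$ has index at most $2^{\epsilon\ell}$ in $G/R$.

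The socle $P=P_1\times\cdots\times P_k$ of $G/R$ is a product of nonabelian simple groups, and $G/R$ embeds in its automorphism group. A permutation group of degree $k$ with no alternating composition factor of degree greater than $b$ has order at most $(b!)^k$ \cite{Maroti}. Apply this to the action on the $P_i$, and use $|\mathrm{Aut}(P_i)|\le b!$. We obtain $\log|G/R|\le\alpha k$, and hence $k\ge\ell/(2\alpha)=4\epsilon\ell$.

Suppose that exactly $m$ of the $P_i$ are not contained in $Q$. Consider the permutation module of $P$ on the cosets of $P\cap Q$. Each of these $m$ factors is normal in $P$, so all of its orbits have size at least $2$. It therefore fixes a subspace of at most half the dimension. By averaging, some irreducible constituent is nontrivial on at least $m/2$ factors, and so has dimension at least $2^{m/2}$. The whole module has dimension at most $2^{\epsilon\ell}$. Thus $m\le2\epsilon\ell$.

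The product $K$ of the $P_i$ contained in $Q$ is normal in $Q$, and $\log|K|\ge k-m\ge2\epsilon\ell$. Theorem \ref{ThmReduce} and Lemma \ref{LemSimple} now give $\tau(Q)\le O_b(\sqrt\ell)+\tau_b((1-\epsilon)\ell)$, which proves (\ref{Recurrence}).
\end{proof}

Malandro's reduction \cite{Malandro} states that $\Cplx(S)\le\Cplx(\zeta_S)+\sum_kr_k^2\Cplx(G_k)$, where $\Cplx(\zeta_S)$ is the complexity of the zeta transform of the natural order on $S$. Since $\sum_kr_k^2|G_k|=|S|$, we have the following.

\begin{cor}
If $S$ is a finite inverse semigroup with $|S|\ge4$ whose maximal subgroups lie in $\mathcal G_b$, then
\[
\Cplx(S)\le\Cplx(\zeta_S)+O_b\bigl(|S|\sqrt{\log|S|\log\log|S|}\bigr).
\]
\end{cor}

\section{Future Directions}
\label{SecFuture}

For solvable groups of unbounded derived length, our bounds still differ by a factor of at most $O(\sqrt{\log\log|G|})$. The loss occurs when many terms of the derived series contribute comparably to $\log|G|$. We do not know whether it is necessary.

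For arbitrary groups we have proved only the lower bound. It shows that the exponent in a conjectured $O(|G|\log^c|G|)$ algorithm cannot be less than $1/2$ for any infinite family. Whether some fixed exponent suffices for all groups remains open. It would also be interesting to decide whether the symmetric groups and the rook monoids attain the exponent $1/2$, or whether they are strictly harder than abelian groups of the same order.

\begin{thebibliography}{99}

\bibitem{Alman} J. Alman, preprint on $O(N\sqrt{\log N})$ circuits for abelian Fourier transforms, 2026, Theorems 1.1 and 1.2. Cited through \cite{Ye}, where it is reference [Alm26b].

\bibitem{Baum} U. Baum, Existence and efficient construction of fast Fourier transforms on supersolvable groups, {\em Comput. Complexity} 1 (1991).

\bibitem{BC} U. Baum and M. Clausen, Some lower and upper complexity bounds for generalized Fourier transforms and their inverses, {\em SIAM J. Comput.} 20 (1991).

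\bibitem{BCS} P. B\"urgisser, M. Clausen and M. A. Shokrollahi, {\em Algebraic Complexity Theory}, Springer, 1997.

\bibitem{Glasby} S. P. Glasby, The composition and derived lengths of a soluble group, {\em J. Algebra} 120 (1989).

\bibitem{Malandro} M. E. Malandro, Fast Fourier transforms for finite inverse semigroups, {\em J. Algebra} 324 (2010).

\bibitem{Maroti} A. Mar\'oti, On the orders of primitive groups, {\em J. Algebra} 258 (2002).

\bibitem{Maslen} D. K. Maslen, The efficient computation of Fourier transforms on the symmetric group, {\em Math. Comp.} 67 (1998).

\bibitem{OANine} OpenAI, An upper bound of 9/4 for the matrix multiplication exponent, preprint, 2026.

\bibitem{OAFourier} OpenAI, preprint on lower and upper bounds for Fourier circuits, 2026. Cited through \cite{Ye}, where it is reference [Ope26c].

\bibitem{OAFlat} OpenAI, preprint containing the existence theorem for spectral flats, 2026. Cited through \cite{Ye}, where it is reference [Ope26d].

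\bibitem{Steinberg} B. Steinberg, M\"obius functions and semigroup representation theory II, {\em Adv. Math.} 217 (2008).

\bibitem{Tomar} T. S. Tomar, Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth, arXiv:2612.00720.

\bibitem{Umans} C. Umans, Fast generalized DFTs for all finite groups, {\em Proc. FOCS} 2019, arXiv:1901.02536.

\bibitem{Valiant} L. G. Valiant, Graph-theoretic arguments in low-level complexity, {\em Proc. MFCS} 1977.

\bibitem{Ye} L. Ye, Depth--size tradeoffs for the Walsh--Hadamard transform, arXiv:2612.27217.

\bibitem{NC} Exponential lower bounds for non-commutative circuits, arXiv:2612.06725.

\bibitem{Solv} Quasi-linear Fourier transforms for solvable groups and for $SL_2(\mathbb F_q)$, arXiv:2612.42441.

\end{thebibliography}

\end{document}
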